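\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\ce}{\mathrm{e}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\xbar}{\overline{x}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Ex}[1]{\mathbf{E}\left[\,#1\,\right]}
\newcommand{\Exs}[1]{\mathbf{E}^{*}\left[\,#1\,\right]}
\newcommand{\Pro}[1]{\mathbf{Pr}\left[\,#1\,\right]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

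\title{\textbf{A Short Proof of Tight Bounds for\\ Randomized Load Balancing on Arbitrary Networks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the balancing of indivisible tokens in a network. In every round,
matched nodes split their tokens evenly, and a fair coin decides who receives a
leftover token. Sauerwald and Sun proved that on regular graphs this protocol
reaches a constant discrepancy within the spectral bound on the running time of
continuous load balancing. Berenbrink et al.\ later obtained discrepancy $3$ on
all graphs. Both proofs go through several stages and rest on the negative
dependence of token movements.

We give a short, self-contained proof based on one potential function, which
decreases geometrically at the rate of the spectral gap. The proof also gives a
stronger result: on every connected graph the discrepancy drops to $2$, which is
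best possible, and the failure probability is polynomially small.
\end{abstract}

\section{Introduction}

Suppose that $n$ processors, joined by the edges of a graph, hold different
numbers of identical jobs (\emph{tokens}). They wish to even out their loads
using local communication only. In the \emph{matching model}, each round
specifies a matching, and the two endpoints of every matching edge share their
tokens as equally as they can. The matchings are either drawn at random (the
\emph{random matching model}) or repeated with some period $d$ (the
\emph{balancing circuit model}). Progress is measured by the
\emph{discrepancy}, the largest load minus the smallest one.

If tokens may be cut into pieces (the \emph{continuous case}), the process is
linear. An initial discrepancy $K$ then falls to $1$ within
$\Oh\big(\frac{\log(Kn)}{1-\lambda}\big)$ rounds or periods, where $1-\lambda$
is the relevant spectral gap \cite{MG96,RSW98,BGPS06}. We call this the
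\emph{spectral bound}. With whole tokens (the \emph{discrete case}), every
matching edge may commit a rounding error, and the question is how much
imbalance these errors leave behind.

Rabani, Sinclair and Wanka \cite{RSW98} bounded the accumulated error by means
of the local divergence, and obtained discrepancy
$\Oh\big(\frac{d\log n}{1-\lambda}\big)$ for balancing circuits. Friedrich and
Sauerwald \cite{FS09} analyzed randomized rounding. On expanders they reached a
constant discrepancy, exceeding the spectral bound by a factor of
$(\log\log n)^3$.

Sauerwald and Sun \cite{SS12} proved that a constant discrepancy is reached
within the spectral bound, for random matchings on regular graphs and for
circuits of constant period. They first show that tokens move like negatively
correlated random walks, which brings the discrepancy down to
$(\log n)^{\varepsilon}$. They then thin out the excess tokens using canonical
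paths and a polynomial potential. Finally, they remove the remaining ones using
a second potential and a case distinction on the degree and the spectral gap.

Berenbrink, Friedetzky, Kaaser and Kling \cite{BFKK19} gave an elementary
proof of discrepancy $2$ for the complete graph with one random edge per round.
The work closest to ours is by Berenbrink, Els\"asser, Friedetzky,
Hosseinpour, Kaaser, Kling and Sauerwald \cite{BEFHKKS25}. They simplified the
framework of \cite{SS12} and proved discrepancy $3$ on arbitrary graphs, for
all matching sequences that satisfy a global and a local mixing condition. To
this end they assign heights to tokens, establish negative association for the
resulting process, analyze instances with $\Oh(n)$ tokens, and reduce the general
case to these instances.

\paragraph{Our Results}
We give a direct proof of the following theorem. The two models, the matrices
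$\bP$ and $\M$, and the parameter $\lambda(\cdot)$ are as in \cite{SS12} and
are recalled in Section~\ref{sec:matching}.

\begin{theorem}\label{thm:main}
Let $G$ be any connected graph with $n\ge 2$ nodes, let the initial load vector
have discrepancy at most $K$, where $K\ge1$, and let $c>0$ be any constant.
There is a round $\tau$, with
$\tau=\Oh\big(\frac{\log(Kn)}{1-\lambda(\bP)}\big)$ in the random matching model
and $\tau=\Oh\big(\frac{d\cdot\log(Kn)}{1-\lambda(\M)}\big)$ in the balancing
circuit model, such that for all $t\ge\tau$,
\[
 \Pro{\disc\big(x^{(t)}\big)\le 2}\ \ge\ 1-(Kn)^{-c}
 \qquad\text{and}\qquad
 \Ex{\disc\big(x^{(t)}\big)}\ \le\ 2+(Kn)^{-c}.
\]
\end{theorem}

The main theorem of Sauerwald and Sun \cite[Theorem~1.1]{SS12} asserts
discrepancy at most $c_2$ with probability $1-\exp(-(\log n)^{c_1})$, for some
constants $c_1,c_2>0$, together with constant expected discrepancy. Taking
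$c=1$ above gives all of this with $c_1=1$ and $c_2=2$, and without assuming
that $G$ is regular or that $d$ is constant. Table~\ref{tab:comparison}
compares the results. The value $2$ cannot be replaced by $1$
(Remark~\ref{rem:tight}).

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Graphs} & \textbf{Discrepancy} & \textbf{Failure probability} & \textbf{Reference}\\
\midrule
Regular, with $d=\Oh(1)$ for circuits & $\Oh(1)$ & $\exp(-(\log n)^{c_1})$ & \cite{SS12}\\
Arbitrary & $\Oh((\log n)^{\varepsilon})$ & $\exp(-\frac15(\log n)^{\varepsilon})$ & \cite{SS12}\\
Arbitrary & $3$ & $\exp(-(\log n)^{1-\varepsilon})$ & \cite{BEFHKKS25}\\
Arbitrary & $2$ & $(Kn)^{-c}$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Discrepancy reached within the spectral bound. The constants
$\varepsilon,c>0$ are arbitrary.}\label{tab:comparison}
\end{table}

\paragraph{Our Techniques}
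We multiply the excess load of a node $w$ by an exponential weight
$\exp(\ip{b}{x}-\|b\|^2/4)$, where $x$ is the load vector and $b$ is a test
vector that sums to zero and has its maximum $1/2$ at $w$. We then trace this
product backwards in time. In each round the matching averages $b$, and we raise
$b$ back to $1/2$ at the node from which the excess came. That node is
overloaded, so raising $b$ there increases the weight, and the increase pays for
all costs of the round. What remains is the shrinking of $\|b\|$ under
averaging, which is exactly what the spectral gap measures. The argument needs no
labelled tokens, no negative dependence, no local mixing estimates and no
reduction to sparse load vectors.

Several ingredients are borrowed. The first statement of
Lemma~\ref{lem:rounding} is the exponential-moment form of the bound on the local
$2$-divergence and its use with Azuma's inequality in
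\cite[Section~3]{SS12}. Counting the tokens above a threshold, and following
excess load along the matchings, are ideas from \cite{FS09,SS12,BEFHKKS25}.
Running a test function backwards is the usual method of duality for particle
systems \cite{Lig85,AL12}. What is new, to our knowledge, is the pinned test
vector of Lemma~\ref{lem:pin} and the potential built from it. We prove
everything that we use.

\paragraph{Organization}
Section~\ref{sec:matching} defines the models and records the one property of
the matchings that we need. Section~\ref{sec:round} analyzes a single round.
Section~\ref{sec:main} introduces the potential and proves
Theorem~\ref{thm:main}.

\paragraph{Basic Notations}
The graph $G=(V,E)$ has node set $V=\{1,\dots,n\}$ and maximum degree $\Delta$.
We write $[u:v]$ for an edge $\{u,v\}$ with $u<v$. Vectors are rows, $\one$ is
the all-ones vector, $\ip{\cdot}{\cdot}$ is the standard inner product,
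$\|\cdot\|$ is the Euclidean norm, and $\disc(x):=\max_u x_u-\min_u x_u$.
Logarithms are natural. For a symmetric matrix $\bA$ with eigenvalues
$\lambda_1\ge\dots\ge\lambda_n$ we put
$\lambda(\bA):=\max\{|\lambda_2|,|\lambda_n|\}$, and for a non-symmetric one we
put $\lambda(\bA):=\lambda(\bA\bA^{\T})$.

\section{The Matching Model}\label{sec:matching}

We identify the matching of round $t$ with the symmetric, doubly stochastic
matrix $\M^{(t)}$ that averages the two coordinates of each matching edge and
leaves all other coordinates alone. Let
$\M^{[s,t]}:=\M^{(s)}\cdots\M^{(t)}$, the empty product being the identity
$\bI$. Since $y^2+z^2-2\big(\frac{y+z}{2}\big)^2=\frac12(y-z)^2$, every
$a\in\mathbb{R}^n$ satisfies
\begin{equation}\label{eq:energy}
 \|a\|^2-\big\|a\M^{(t)}\big\|^2=\frac12\sum_{[u:v]\in\M^{(t)}}(a_u-a_v)^2 .
\end{equation}
In particular, no product of matching matrices increases the norm of a vector.

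\subsection{Balancing Circuit and Random Matching Model}

A \emph{balancing circuit} repeats fixed matchings $\M^{(1)},\dots,\M^{(d)}$
periodically. Its round matrix is $\M:=\M^{[1,d]}$, and we assume
$\lambda(\M)<1$. In this model we set $\gamma:=1-\lambda(\M)$.

In the \emph{random matching model}, the matchings of different rounds are
independent, and each of them contains any given edge with probability at least
$c_{\min}/\Delta$, for a constant $c_{\min}>0$. The diffusion matrix is
$\bP:=\bI-\mathbf{L}/(2\Delta)$, where $\mathbf{L}$ is the Laplacian of $G$. In
this model we set $d:=1$ and $\gamma:=c_{\min}(1-\lambda(\bP))$.

In both models, a \emph{block} consists of the rounds $t+1,\dots,t+d$, where
$t$ is a multiple of $d$. The matchings of different blocks are independent.

\subsection{The Continuous Case}

Let $x^{(0)}\in\mathbb{Z}^n$ be the initial load vector and let $\xbar$ be its
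average. In the continuous case, the load vector after round $t$ is
$\xi^{(t)}:=x^{(0)}\M^{[1,t]}$. The following standard estimate
(cf.\ \cite{MG96,RSW98}) allows us to treat the two models together.

\begin{lemma}\label{lem:gap}
Let $\bA=\M^{[t+1,t+d]}$ be the matrix of a block. Then for every fixed
$a\perp\one$, both $\Ex{\|a\bA\|^2}$ and $\Ex{\|a\bA^{\T}\|^2}$ are at most
$(1-\gamma)\|a\|^2$.
\end{lemma}

\begin{proof}
For a balancing circuit, $\bA=\M$. The symmetric matrices $\M\M^{\T}$ and
$\M^{\T}\M$ have the same eigenvalues, and $\one$ is an eigenvector of both for
the largest eigenvalue $1$. Their second largest eigenvalue is $\lambda(\M)$ if
$\M$ is not symmetric, and $\lambda(\M)^2\le\lambda(\M)$ if it is. This gives
both bounds. For random matchings, $\bA=\bA^{\T}$, and \eqref{eq:energy} yields
\[
 \|a\|^2-\Ex{\|a\bA\|^2}\ \ge\ \frac{c_{\min}}{2\Delta}\sum_{[u:v]\in E}(a_u-a_v)^2
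 \ =\ c_{\min}\cdot a(\bI-\bP)a^{\T}\ \ge\ \gamma\|a\|^2 . \qedhere
\]
\end{proof}

The vector $\xi^{(t)}-\xbar\one=(x^{(0)}-\xbar\one)\M^{[1,t]}$ is orthogonal to
$\one$, and its squared norm is at most $nK^2$ for $t=0$. Applying
Lemma~\ref{lem:gap} to $k$ blocks in turn, and then Markov's inequality, we get
\begin{equation}\label{eq:cont}
 \Pro{\big\|\xi^{(kd)}-\xbar\one\big\|>\tfrac14}\ \le\ 16nK^2(1-\gamma)^k .
\end{equation}

\subsection{The Discrete Case}

Let $x^{(t)}\in\mathbb{Z}^n$ be the load vector after round $t$. For each edge
$[u:v]\in\M^{(t)}$, the new loads are
\begin{equation}\label{eq:step}
 x^{(t)}_u=\frac{x^{(t-1)}_u+x^{(t-1)}_v}{2}+e_{u,v},\qquad
 x^{(t)}_v=\frac{x^{(t-1)}_u+x^{(t-1)}_v}{2}-e_{u,v}.
\end{equation}
The rounding error $e_{u,v}$ is $0$ if $x^{(t-1)}_u+x^{(t-1)}_v$ is even.
Otherwise it is $\pm\frac12$, with the sign given by a fair coin that is
independent of all other coins and of the matchings. Unmatched nodes keep their
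load. Thus the average load remains $\xbar$, the maximum load never rises, and
the minimum load never falls. Also, $-x^{(t)}$ is a run of the same protocol
started from $-x^{(0)}$, so it will be enough to bound the loads from above.

We measure the \emph{excess} of a load $\ell\in\mathbb{Z}$ by
\[
 f(\ell):=\max\{\ell-\theta,0\},\qquad\text{where }
 \theta:=\big\lceil \xbar+\tfrac12\big\rceil .
\]
Note that $f(x_w^{(t)})\le K$ for all $w$ and $t$, and that by integrality
\begin{equation}\label{eq:high}
 f(\ell)>0\quad\Longrightarrow\quad \ell-\xbar\ge\tfrac32 .
\end{equation}

\section{Rounding Errors and Pinned Vectors}\label{sec:round}

Throughout this section we fix one matching matrix $\bA$ and a load vector
$x\in\mathbb{Z}^n$ with average $\xbar$. We write $x'$ for the load vector after
a round with matching $\bA$, so expectations are over the coins of this round.
The \emph{partner} of a node $w$ is the node matched with $w$, or $w$ itself if
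$w$ is unmatched. For $b\in\mathbb{R}^n$ and $w\in V$, define
\[
 \Gamma(b,x):=\exp\Big(\ip{b}{x}-\tfrac14\|b\|^2\Big)
 \qquad\text{and}\qquad
 \Lambda_w(b,x):=f(x_w)\cdot\Gamma(b,x).
\]
The first lemma shows that the term $\frac14\|b\|^2$ absorbs the rounding
errors. For $\Lambda_w$, we pay separately for the single edge at $w$, whose coin
also affects $f(x'_w)$.

\begin{lemma}\label{lem:rounding}
For every $b\in\mathbb{R}^n$, the following statements hold:
\begin{itemize}
\item $\Ex{\Gamma(b,x')}\le\Gamma(b\bA,x)$.
\item If $v$ is the partner of $w$, then
$\displaystyle \Ex{\Lambda_w(b,x')}\le
 \ce^{|b_w-b_v|/2}\cdot\frac{f(x_w)+f(x_v)}{2}\cdot\Gamma(b\bA,x)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:step} and the symmetry of $\bA$, we have
$\ip{b}{x'}=\ip{b\bA}{x}+\sum_{[i:j]\in\bA}(b_i-b_j)e_{i,j}$. Together with
\eqref{eq:energy}, this gives
\[
 \Gamma(b,x')=\Gamma(b\bA,x)\prod_{[i:j]\in\bA}Z_{i,j},
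 \qquad\text{where }
 Z_{i,j}:=\exp\Big((b_i-b_j)e_{i,j}-\tfrac18(b_i-b_j)^2\Big).
\]
The factors $Z_{i,j}$ are independent, and $\Ex{Z_{i,j}}\le1$ because
$\cosh(z)\le\ce^{z^2/2}$. This proves the first statement, and also the second
one if $w$ is unmatched.

If $w$ is matched with $v$, the factor of the edge $\{w,v\}$ is always at most
$\ce^{|b_w-b_v|/2}$, and all other factors are independent of $x'_w$. It remains
to note that, with $s:=x_w+x_v$ and since $\theta$ is an integer,
\[
 \Ex{f(x'_w)}=\frac{f(\lfloor s/2\rfloor)+f(\lceil s/2\rceil)}{2}
 =\frac{\max\{s-2\theta,0\}}{2}\le\frac{f(x_w)+f(x_v)}{2}. \qedhere
\]
\end{proof}

We now restrict the test vector $b$ so that the extra factor
$\ce^{|b_w-b_v|/2}$ can be recovered.

\begin{defi}
A vector $b\in\mathbb{R}^n$ is \emph{pinned at $w$} if $b\perp\one$ and
$b_w=\max_u b_u=\frac12$.
\end{defi}

For $u\in V$, let $q^u$ be the unit vector of $u$ minus $\frac1n\one$. Then
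$q^u\perp\one$ and $\|q^u\|^2=1-\frac1n$, and $\ip{q^u}{y}$ equals $y_u$ minus
the average of $y$. Averaging lowers the peak of a pinned vector, and adding a
multiple of $q^u$ restores it. The next lemma, which is the heart of the proof,
says that we gain from doing so.

\begin{lemma}\label{lem:pin}
Let $b$ be pinned at $w$, and let $v$ be the partner of $w$. Define
\[
 r:=\frac{n}{n-1}\cdot\frac{b_w-b_v}{2}\ \ge 0
 \qquad\text{and}\qquad
 b^u:=b\bA+r\,q^u\quad\text{for }u\in\{w,v\}.
\]
Then $b^u$ is pinned at $u$, it satisfies $\|b^u-b\bA\|\le r$, and
\[
 \Ex{\Lambda_w(b,x')}\ \le\ \ce^{-r/4}\cdot
 \frac{\Lambda_w(b^w,x)+\Lambda_v(b^v,x)}{2}.
\]
\end{lemma}

\begin{proof}
Let $u\in\{w,v\}$. The vector $b\bA$ is orthogonal to $\one$, its entries are at
most $\frac12$, and its entry at $u$ is $\frac{b_w+b_v}{2}$. Adding $rq^u$ raises
this entry by $\frac{b_w-b_v}{2}$, hence to $b_w=\frac12$, and raises no other
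entry. So $b^u$ is pinned at $u$, and $\|b^u-b\bA\|=r\|q^u\|\le r$.

Next we compare $\Gamma(b^u,x)$ with $\Gamma(b\bA,x)$. As $b^u+b\bA$ has average
zero and entries at most $1$,
\[
 \|b^u\|^2-\|b\bA\|^2=r\,\ip{q^u}{b^u+b\bA}\le r .
\]
If $f(x_u)>0$, then \eqref{eq:high} gives
\[
 \ip{b^u}{x}-\ip{b\bA}{x}=r\,(x_u-\xbar)\ge\tfrac32 r ,
\]
and therefore $\Gamma(b^u,x)\ge\ce^{5r/4}\,\Gamma(b\bA,x)$. Hence, whether or not
$f(x_u)$ is positive,
\[
 f(x_u)\cdot\Gamma(b\bA,x)\le\ce^{-5r/4}\,\Lambda_u(b^u,x).
\]
We insert this for $u=w$ and $u=v$ into the second statement of
Lemma~\ref{lem:rounding}. Since $|b_w-b_v|/2\le r$, the claim follows.
\end{proof}

\section{Proof of the Main Theorem (Theorem 1.1)}\label{sec:main}

We show that the expected excess of every node decays exponentially. The proof
uses a potential $\Phi$ that dominates this expectation, and it has two steps:
\begin{enumerate}
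\item \textbf{Bounding the Initial Potential.} Once the continuous process is
nearly balanced, $\Phi$ is at most $K$ (Lemma~\ref{lem:basic}).
\item \textbf{Decreasing the Potential.} Every further block multiplies $\Phi$
by at most $1-\gamma/32$ (Lemma~\ref{lem:drop}).
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main}}

The outcome of these two steps is the following bound, which we prove in
Section~\ref{sec:excess}.

\begin{theorem}\label{thm:excess}
For every node $w$ and every integer $k\ge1$, it holds that
$\Ex{f\big(x_w^{(2kd)}\big)}\le 17nK^3\,\ce^{-\gamma k/32}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta':=\lfloor\xbar-\frac12\rfloor$. The integer $\theta-\theta'$ is less
than $3$, so it is at most $2$. Consequently, for every round $t$,
\[
 D^{(t)}:=\max\big\{\disc\big(x^{(t)}\big)-2,\,0\big\}
 \ \le\ \sum_{w\in V}\max\big\{x^{(t)}_w-\theta,0\big\}
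 +\sum_{w\in V}\max\big\{\theta'-x^{(t)}_w,0\big\}.
\]
The first sum is the total excess of $x^{(t)}$. The second sum is the total
excess of the process $-x^{(t)}$, whose threshold is
$\lceil-\xbar+\frac12\rceil=-\theta'$. Applying Theorem~\ref{thm:excess} to both
processes and using $Kn\ge2$, we obtain
\[
 \Ex{D^{(2kd)}}\le 34n^2K^3\,\ce^{-\gamma k/32}\le (Kn)^9\,\ce^{-\gamma k/32}.
\]
Choose $k:=\lceil 32(c+9)\log(Kn)/\gamma\rceil$ and $\tau:=2kd$, which is of the
stated order in both models. Since $D^{(t)}$ is non-increasing,
$\Ex{D^{(t)}}\le(Kn)^{-c}$ for all $t\ge\tau$. This bounds the expected
discrepancy. As $D^{(t)}$ is a non-negative integer, it also gives
$\Pro{D^{(t)}>0}\le(Kn)^{-c}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:excess}}\label{sec:excess}

Let $t_0:=kd$ and fix the matchings of the rounds $1,\dots,t_0$, which determine
$\xi^{(t_0)}$. In the next two lemmas, expectations are over the later matchings
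and over the coins of \emph{all} rounds. For $t\ge t_0$, define the potential
\[
 \Phi^{(t)}:=\sup\Big\{\ce^{-\|b\|/4}\cdot\Ex{\Lambda_w\big(b,x^{(t)}\big)}
 \ \colon\ w\in V,\ b\text{ is pinned at }w\Big\}.
\]
This is a deterministic number. It is finite, because the loads and the pinned
vectors are bounded.

\begin{lemma}\label{lem:basic}
The following statements hold:
\begin{itemize}
\item For all $w\in V$ and $t\ge t_0$, we have
$\Ex{f\big(x^{(t)}_w\big)}\le\Phi^{(t)}$.
\item If $\|\xi^{(t_0)}-\xbar\one\|\le\frac14$, then $\Phi^{(t_0)}\le K$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $b:=\frac{n}{2(n-1)}\,q^w$ is pinned at $w$ and has $\|b\|\le1$.
Whenever $f(x_w^{(t)})>0$, \eqref{eq:high} gives
$\ip{b}{x^{(t)}}\ge\frac34>\frac14\|b\|^2+\frac14\|b\|$. Hence
$f(x^{(t)}_w)\le\ce^{-\|b\|/4}\Lambda_w(b,x^{(t)})$ always holds, and the first
statement follows.

For the second statement, let $b$ be any pinned vector. We apply the first
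statement of Lemma~\ref{lem:rounding} to the rounds $t_0,t_0-1,\dots,1$, and get
\[
 \Ex{\Gamma\big(b,x^{(t_0)}\big)}
 \le\Gamma\big(b\,\M^{(t_0)}\cdots\M^{(1)},x^{(0)}\big)
 \le\exp\big(\ip{b}{\xi^{(t_0)}}\big).
\]
Since $b\perp\one$, the Cauchy--Schwarz inequality gives
$\ip{b}{\xi^{(t_0)}}=\ip{b}{\xi^{(t_0)}-\xbar\one}\le\|b\|/4$. The claim follows
from $f(x_w^{(t_0)})\le K$.
\end{proof}

We turn to the decrease of the potential. The gain $\ce^{-r/4}$ in
Lemma~\ref{lem:pin} compensates for the length that pinning adds to the test
vector, so that only the contraction by the matchings is left.

\begin{lemma}\label{lem:drop}
If $t\ge t_0$ is a multiple of $d$, then
$\Phi^{(t+d)}\le\big(1-\frac{\gamma}{32}\big)\cdot\Phi^{(t)}$.
\end{lemma}

\begin{proof}
Write $\mathbf{E}^*$ for the expectation conditioned on the matchings of the
rounds $t+1,\dots,t+d$. Let $\bB_0:=\bI$ and $\bB_j:=\M^{(t+j)}\bB_{j-1}$, so
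that $\bB_d=(\M^{[t+1,t+d]})^{\T}$. We prove by induction on
$j\in\{0,\dots,d\}$ that for every $w\in V$ and every $b$ pinned at $w$,
\begin{equation}\label{eq:induction}
 \Exs{\Lambda_w\big(b,x^{(t+j)}\big)}\ \le\ \Phi^{(t)}\cdot\ce^{\|b\bB_j\|/4}.
\end{equation}
For $j=0$ this is the definition of $\Phi^{(t)}$, since $x^{(t)}$ is independent
of the matchings on which we condition. For $j\ge1$, apply Lemma~\ref{lem:pin}
with $\bA=\M^{(t+j)}$ and $x=x^{(t+j-1)}$. The node $v$, the number $r$ and the
vectors $b^w,b^v$ depend only on $w$, $b$ and $\bA$, and not on $x$. We may
therefore take the expectation over $x$ and use the induction hypothesis, which
gives
\[
 \Exs{\Lambda_w\big(b,x^{(t+j)}\big)}\ \le\
 \ce^{-r/4}\cdot\Phi^{(t)}\cdot\max_{u\in\{w,v\}}\ce^{\|b^u\bB_{j-1}\|/4}.
\]
Now \eqref{eq:induction} follows from
\[
 \|b^u\bB_{j-1}\|\le\|b\bA\bB_{j-1}\|+\|(b^u-b\bA)\bB_{j-1}\|\le\|b\bB_j\|+r .
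\]

It remains to average over the matchings of the block. Fix $b$ pinned at $w$,
and let $Y:=1-\|b\bB_d\|^2/\|b\|^2$. Then $0\le Y\le1$, and $\Ex{Y}\ge\gamma$ by
Lemma~\ref{lem:gap}. Pinning guarantees $\|b\|\ge\frac12$, and so
\[
 \|b\|-\|b\bB_d\|=\|b\|\cdot\big(1-\sqrt{1-Y}\big)\ge Y/4 .
\]
Using \eqref{eq:induction} with $j=d$, and $\ce^{-z}\le1-z/2$ for $z\in[0,1]$, we
conclude that
\[
 \ce^{-\|b\|/4}\cdot\Ex{\Lambda_w\big(b,x^{(t+d)}\big)}
 \ \le\ \Phi^{(t)}\cdot\Ex{\ce^{-Y/16}}
 \ \le\ \Big(1-\frac{\gamma}{32}\Big)\cdot\Phi^{(t)} .
\]
Taking the supremum over $w$ and $b$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:excess}]
Suppose that the first $t_0=kd$ matchings satisfy
$\|\xi^{(t_0)}-\xbar\one\|\le\frac14$. Then Lemma~\ref{lem:basic} and $k$
applications of Lemma~\ref{lem:drop} bound the conditional expectation of
$f(x_w^{(2kd)})$ by $\Phi^{(2kd)}\le K(1-\gamma/32)^k$. For all other outcomes of
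these matchings we use $f(x_w^{(2kd)})\le K$. By \eqref{eq:cont}, the
unconditional expectation therefore satisfies
\[
 \Ex{f\big(x_w^{(2kd)}\big)}\le K\Big(1-\frac{\gamma}{32}\Big)^k
 +K\cdot16nK^2(1-\gamma)^k\le17nK^3\,\ce^{-\gamma k/32}. \qedhere
\]
\end{proof}

\begin{rem}\label{rem:tight}
A folklore example shows that discrepancy $1$ cannot be guaranteed within the
spectral bound. Take the complete graph with $n$ even, uniformly random perfect
matchings, and the initial loads $(2,0,1,\dots,1)$. Here
$1-\lambda(\bP)\ge\frac12$, so the spectral bound is $\Oh(\log n)$. The
discrepancy stays at $2$ until the nodes with loads $2$ and $0$ are matched with
each other, and this happens within $t$ rounds with probability at most
$t/(n-1)$.
\end{rem}

\begin{thebibliography}{9}

\bibitem{AL12}
D.~Aldous and D.~Lanoue.
A lecture on the averaging process.
\emph{Probability Surveys}, 9:90--102, 2012.

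\bibitem{BEFHKKS25}
P.~Berenbrink, R.~Els\"asser, T.~Friedetzky, H.~Hosseinpour, D.~Kaaser,
P.~Kling, and T.~Sauerwald.
(Almost) perfect discrete iterative load balancing.
arXiv:2510.15473, 2025.

\bibitem{BFKK19}
P.~Berenbrink, T.~Friedetzky, D.~Kaaser, and P.~Kling.
Tight \& simple load balancing.
In \emph{Proc.\ IPDPS}, 2019. See also arXiv:1808.05389.

\bibitem{BGPS06}
S.~Boyd, A.~Ghosh, B.~Prabhakar, and D.~Shah.
Randomized gossip algorithms.
\emph{IEEE Transactions on Information Theory}, 52(6):2508--2530, 2006.

\bibitem{FS09}
T.~Friedrich and T.~Sauerwald.
Near-perfect load balancing by randomized rounding.
In \emph{Proc.\ 41st STOC}, pages 121--130, 2009.

\bibitem{MG96}
B.~Ghosh and S.~Muthukrishnan.
Dynamic load balancing by random matchings.
\emph{Journal of Computer and System Sciences}, 53(3):357--370, 1996.

\bibitem{Lig85}
T.~M. Liggett.
\emph{Interacting Particle Systems}.
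Springer, 1985.

\bibitem{RSW98}
Y.~Rabani, A.~Sinclair, and R.~Wanka.
Local divergence of Markov chains and the analysis of iterative load balancing
schemes.
In \emph{Proc.\ 39th FOCS}, pages 694--705, 1998.

\bibitem{SS12}
T.~Sauerwald and H.~Sun.
Tight bounds for randomized load balancing on arbitrary network topologies.
In \emph{Proc.\ 53rd FOCS}, pages 341--350, 2012. Full version:
arXiv:1201.2715, whose numbering we follow.

\end{thebibliography}

\end{document}
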